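\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\lan}[1]{\langle #1\rangle}
\newcommand{\Crt}{\mathrm{Crt}}
\newcommand{\Pack}{\mathrm{Pack}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\D}{\mathcal D}
\newcommand{\bY}{\mathbf Y}
\newcommand{\eps}{\epsilon}

\title{Quenched Complexity of the $p$-spin Hamiltonian\\ with a Non-Rotationally Invariant Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

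\begin{document}
\maketitle

\begin{abstract}
We study the typical number of critical points of the pure $p$-spin Hamiltonian on $\R^N$, confined by a polynomial-type single-site potential. We prove that its exponential growth rate, the quenched complexity, converges to a deterministic limit, for the total count and above all but countably many energy levels. This limit is not the annealed complexity of Chen, Lu and Sen: their formula is positive on an interval of energies above the ground state. In particular, their upper bound for the ground state energy is strict.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

The Kac--Rice formula gives the mean number of critical points of a Gaussian landscape, and it has yielded the annealed complexity of many spin glasses \cite{Fyo,ABC,AB}. A typical landscape, however, is described by the quenched complexity, the growth rate of the number itself. The mean can be carried by rare samples, and the replica method predicts that the two rates often differ \cite{RBBC,KK}. To our knowledge, a positive quenched complexity has been shown to exist only where a second moment computation identifies it with the annealed one.

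We prove existence without such an identification for the model of Chen, Lu and Sen \cite{CLS}. For an integer $p\ge2$ and independent standard normal $g_{i_1,\dots,i_p}$, let
\[
H_N(\sigma)=X_N(\sigma)-\sum_{i=1}^NV(\sigma_i),\qquad
X_N(\sigma)=\frac1{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^Ng_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad\sigma\in\R^N .
\]

\begin{assumption}\label{ass}
The function $V:\R\to[0,\infty)$ is even and $C^2$. For some $p<q_1\le q_2$, $q>p$ and $C>0$:
\begin{enumerate}[label=($\dagger$.\arabic*)]
\item\label{A1} each of $V(x)$, $xV'(x)$, $x^2V''(x)$ lies between $C^{-1}$ and $C$ times $|x|^{q_1}+|x|^{q_2}$;
\item\label{A2} $xV'(x)\ge qV(x)$ and $xV''(x)\ge(q-1)V'(x)$ for $x>0$;
\item\label{A3} $V''$ is locally Lipschitz, and $|V'''(x)|\le C(1+|x|^{q_2-1})$ almost everywhere.
\end{enumerate}
\end{assumption}

This assumption is in force throughout. The first two conditions are those of \cite{CLS}. All three hold for finite sums $\sum_ic_i|x|^{r_i}$ with $c_i>0$, $r_i>p$ and $r_i\ge3$.

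Let $\Crt_N(B)$ count the critical points with $H_N\in B$. Put $\nn\sigma=\|\sigma\|_2/\sqrt N$ and
\[
e(x)=p^{-1}xV'(x)-V(x),\qquad E(\sigma)=\frac1N\sum_ie(\sigma_i).
\]
By homogeneity of $X_N$, every critical point satisfies $H_N=NE\ge0$. In \cite[Theorem 1.3 and Proposition 1.5]{CLS}, the annealed complexity
\[
\Sigma(u)=\lim_{N\to\infty}\frac1N\log\E\,\Crt_N([Nu,\infty))
\]
is computed, and $u_N=N^{-1}\max H_N$ is asymptotically bounded by $u_c=\inf\{u\ge0:\Sigma(u)<0\}$.

We will show that the quenched complexity is the entropy of well separated approximate critical points. A set is \emph{$\delta$-separated} if its points are at mutual $\nn\cdot$-distance at least $\delta$.

\begin{definition}
Let $\Pack_N(\delta,\eps,I)$ be the largest size of a $\delta$-separated subset of
\[
\{\sigma:\nn{\nabla H_N(\sigma)}\le\eps,\ E(\sigma)\in I\}.
\]
The pair $(I,s)$ is \emph{attainable} if there is $\delta>0$ such that $\P(\Pack_N(\delta,\eps,I)\ge e^{sN})\to1$ for every $\eps>0$. For $u>0$, set
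\[
\Theta(u)=\sup\{s>0:(I,s)\text{ is attainable for every open interval }I\ni u\},
\]
with $\sup\emptyset=0$. Set $\Theta(0)=\frac12\log(p-1)$, and $\Theta=0$ on $(-\infty,0)$.
\end{definition}

\begin{theorem}\label{main}
For every Borel set $B\subseteq\R$ and $\kappa>0$, with probability tending to one,
\[
\sup_{B^\circ}\Theta-\kappa\le\frac1N\log\bigl(1+\Crt_N(NB)\bigr)\le\sup_{\overline B}\Theta+\kappa .
\]
In particular, $N^{-1}\log\Crt_N(\R)\to\sup\Theta$ in probability. Moreover, for all but countably many $u$,
\[
\frac1N\log\bigl(1+\Crt_N([Nu,\infty))\bigr)\to\sup_{v\ge u}\Theta(v)\quad\text{in probability.}
\]
\end{theorem}

The next proposition explains the value of $\Theta(0)$. For $p\ge3$, it shows that $\Theta$ is positive on an interval.

\begin{proposition}\label{low}
We have
\[
\lim_{u\downarrow0}\limsup_{N\to\infty}\frac1N\log\E\,\Crt_N([0,Nu])\le\frac12\log(p-1)\le\liminf_{u\downarrow0}\Theta(u).
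\]
\end{proposition}

In the spherical pure $p$-spin model, the annealed complexity vanishes exactly at the ground state energy \cite{ABC}. Here this fails for every $p$ and every potential in our class.

\begin{theorem}\label{top}
Let $u_*=\inf\{u:\P(u_N\ge u)\to0\}$. Then $\Sigma(u)>0$ for some $u>u_*$. In particular $u_*<u_c$, and the quenched and annealed complexities differ on an interval.
\end{theorem}

\begin{remark}
We do not obtain a closed formula for $\Theta$. For $p=2$ we do not prove that $\Theta$ is positive somewhere, and \ref{A3} excludes the potentials $|x|^r$ with $2<r<3$.
\end{remark}

We end with a comparison to earlier work; see \cite{SubS} for a survey. For spherical pure models, Subag \cite{Sub} proved that the count concentrates around its mean beyond the threshold energy. Subag and Zeitouni \cite{SZ} treated the other energies for $p\ge32$. Moments also match on the exponential scale for some mixtures \cite{BSZ}. By Theorem \ref{top}, matching moments cannot give Theorem \ref{main}.

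Huang and Sellke \cite{HS} constructed exponentially many separated approximate critical points in multi-species spherical models. They asked whether exponentially many exact ones exist with high probability, and what their quenched exponential order is. Proposition \ref{lift} carries out the passage from approximate to exact points for the present model.

Ho \cite{Ho} proved that the free energy of non-convex vector spin glasses converges, and Chen, Ho and Issa \cite{CHI} identified the limit. Their Hamiltonians are linear in the disorder. The constraint $\nabla H_N\approx0$ is not, and Theorem \ref{fe} supplies the convergence that we need.

\section{Notation and Structure}

\subsection{Notations}

\begin{itemize}
\item For vectors and matrices, $\|\cdot\|$ is the Euclidean or operator norm. Functions and products act on vectors coordinatewise. We write $\mathsf n_\eta(A)$ for the number of eigenvalues of $A$ in $[-\eta,\eta]$, and $I^\kappa$ for the closed $\kappa$-neighborhood of $I$. We set $b=220p$.
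\item For a homogeneous polynomial $X$ of degree $p$, let $N\|X\|$ be the maximum of its symmetric $p$-linear form on vectors with $\nn\cdot\le1$. The variable $\|X_N\|$ is $N^{-1/2}$-Lipschitz in $g$ and has bounded mean. We fix $C_p$ with $\P(\|X_N\|>C_p)\le e^{-N}$.
\item With $r=\lan{\sigma,\tau}/N$,
\begin{equation}\label{cov}
\mathrm{Cov}(\nabla X_N(\sigma),\nabla X_N(\tau))=pr^{p-1}I_N+p(p-1)r^{p-2}\tau\sigma^\top/N .
\end{equation}
Also $\nabla^2X_N(\sigma)\sigma=(p-1)\nabla X_N(\sigma)$. The compression of $\nabla^2X_N(\sigma)$ to $\sigma^\perp$ is independent of $\nabla X_N(\sigma)$. It is a GOE matrix with off-diagonal variance $p(p-1)\nn\sigma^{2p-4}/N$.
\item Unless stated otherwise, $I$ is a compact interval with $u_0=\min I>0$, and $0<\kappa<u_0/4$. Constants $c,C$ may depend on $p,V,u_0$.
\item Let $H=X-\sum_iV(\sigma_i)$ with $\|X\|\le C_p$. If $\nn{\nabla H(\sigma)}\le1$, then $c\nn\sigma^{q_2-1}\le\nn{V'(\sigma)}\le1+C\nn\sigma^{p-1}$. So $\nn\sigma$, $\nn{V'(\sigma)}$ and $E(\sigma)\le\nn\sigma\,\nn{V'(\sigma)}$ are bounded. If also $E(\sigma)\ge u_0/2$, then $\sigma$ lies in
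\[
\D=\{\sigma:R^{-1}\le\nn\sigma\le R,\ \nn{V'(\sigma)}\le R\}
\]
for a suitable constant $R$. On $\D$ we have $\sum_i|\sigma_i|^{2q_2-2}\le CN$.
\end{itemize}

\subsection{Sketch of Proof: New Challenges}

\noindent\textbf{Challenge 1: The count is not a Lipschitz function of the disorder.}
Packing numbers are stable under small changes of $g$, so we compare the count with them. A conditional Kac--Rice estimate shows that small balls contain few critical points. The converse is harder, because the Hessian need not have a spectral gap and Newton's method does not apply.

We therefore reveal the disorder in pieces of decreasing size. At each scale, a Newton step corrects the directions with large eigenvalues, and we keep the points at which the new piece happens to reduce the gradient in the other directions. This use of Sudakov's inequality follows Talagrand's treatment of an added perceptron constraint \cite{Tal,NS}. The last scale uses a second moment on a well spread subfamily, selected by an extremal argument as in \cite{ALWZ}.

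\medskip
\noindent\textbf{Challenge 2: Existence of the limit.}
We compare a system of size $kn$ with $k$ independent systems of size $n$, as in \cite{GT}. The interpolation error is small if all blocks have the same overlap. From \cite{Ho,CHI} we take the idea that, under a weak cascade of fields, the disorder is log-concave given the spins, which makes overlaps concentrate. In \cite{CHI} this log-concavity is credited to Aronow and Lopatto.

For our nonlinear weights, we can use it only on one thin slice of the disorder at a time. Conditioning on the other slices destroys the symmetry between blocks. We restore the symmetry with a penalty that grows along the interpolation, and then show that the penalty costs nothing in the large system.

\subsection{Structure of the Paper}

Sections \ref{s:cluster} and \ref{s:lift} resolve Challenge 1. Section \ref{s:size} resolves Challenge 2 and proves Theorem \ref{main}. Section \ref{s:analysis}, which is independent of these, proves Proposition \ref{low} and Theorem \ref{top}. The appendix states the quoted tools.

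\section{Clusters of Critical Points}\label{s:cluster}

\begin{proposition}\label{cluster}
For all small $\delta$, depending on $I$ and $\kappa$, and all $s$,
\[
\P(\Crt_N(NI)\ge e^{sN})\le\P(\Pack_N(\delta,\delta^b,I)\ge e^{(s-\kappa)N})+o(1).
\]
\end{proposition}

\subsection{Small Eigenvalues of the Hessian}

Restricted invertibility was used for estimates of the following type by Nguyen \cite{Ngu}.

\begin{lemma}\label{crowd}
Let $M$ be a symmetric matrix of size at most $N$. Suppose that its entries on and above the diagonal are independent Gaussians, with arbitrary means and variances at least $c/N$. For $k\ge8$,
\[
\P(\mathsf n_\eta(M)\ge k)\le2^N\bigl(C\eta(N/k)^{3/2}\bigr)^{k^2/128}.
\]
\end{lemma}

\begin{proof}
On this event, $\Im(M-i\eta)^{-1}\ge P/(2\eta)$ for a projection $P$ of rank $k$. By Theorem \ref{tools}(i), there is an index set $J$ of size $\lfloor k/4\rfloor$ such that the block $Q=((M-i\eta)^{-1})_{JJ}$ has $\Im Q\ge k/(8N\eta)$. Hence $\|Q^{-1}\|\le8N\eta/k$.

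Fix $J$. By Schur's formula, $\Re(Q^{-1})-M_{JJ}$ is independent of $M_{JJ}$. Given the other entries, the $d\ge k^2/128$ free entries of $M_{JJ}$ must therefore lie in a fixed ball of radius $8N\eta/\sqrt k$. This has probability at most $(C\sqrt N\cdot N\eta/\sqrt{kd})^d$. Sum over $J$.
\end{proof}

Set $\eta_*=\exp(-N^{0.45})$, and let $\bar\eta$ be a small constant. We call $H=X-\sum_iV(\sigma_i)$ \emph{regular} if $\|X\|\le C_p$ and, for all $\sigma\in\D$,
\begin{align}
\mathsf n_\eta(\nabla^2H(\sigma))&\le\eta^{1/3}N+100\sqrt N&&\text{for all }\eta\le\bar\eta,\label{R2}\\
\mathsf n_{\eta_*}(\nabla^2H(\sigma))&\le N^{0.3}&&\text{if }\nn{\nabla H(\sigma)}\le\eta_*.\label{R3}
\end{align}

\begin{lemma}\label{reg}
For large $N$ and each $a\in[1/2,1]$, the function $aX_N-\sum_iV(\sigma_i)$ is regular with probability at least $1-3e^{-N}$.
\end{lemma}

\begin{proof}
The functions $x,V'(x),V''(x)$ are Lipschitz functions of $l(x)=\int_0^x(1+|y|^{q_2-1})dy$, and $\|l(\sigma)\|_1\le CN$ on $\D$. Take a grid of mesh $\eta$ in the coordinates $l(\sigma_i)$, and choose one point of $\D$ in each cell that meets $\D$. This net has at most $(C/\eta)^N$ points. If $\|X_N\|\le C_p$, moving within a cell changes the gradient by at most $C\eta\sqrt N$ and the Hessian by at most $C\eta$.

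Suppose that \eqref{R2} fails. By interlacing, for some dyadic $\eta\le2\bar\eta$ and some net point $\sigma$, the Hessian compressed to $\sigma^\perp$ has at least $\frac12\eta^{1/3}N+50\sqrt N$ eigenvalues in $[-C\eta,C\eta]$. By Lemma \ref{crowd}, this has probability at most $(C/\eta)^N(C\eta^{1/2})^{19N}\le\eta^N$, which we sum over $\eta$.

For \eqref{R3}, a net point has $\nn{\nabla H}\le C\eta_*$ with probability at most $(C\eta_*)^N$, independently of the compressed Hessian. So the failure probability is at most $C^N(C\eta_*N^{3/2})^{cN^{0.6}}\le e^{-N}$.
\end{proof}

\subsection{Proof of Proposition \ref{cluster}}

Let $\eps=\delta^{b+1}$ and $H=\sqrt{1-\eps^2}X_N-\sum_iV(\sigma_i)$, and let $X$ be an independent copy of $X_N$. Then $H+\eps X$ has the law of $H_N$. Condition on $X_N$, assume that $H$ is regular, and work on the event $\mathcal A=\{\|X\|\le C_p\}$. The critical points of $H+\eps X$ with $E\in I$ lie in
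\[
\mathcal C=\{\sigma\in\D:E(\sigma)\in I,\ \nn{\nabla H(\sigma)}\le C\eps\}.
\]
On $\mathcal C$ we have $\nn{\nabla H_N}\le\delta^b$. So $\mathcal C$ is covered by at most $\Pack_N(\delta,\delta^b,I)$ balls $\mathcal B=\{\tau:\nn{\tau-\sigma}\le\delta\}$ with $\sigma\in\mathcal C$. By Markov's inequality, it suffices to bound by $e^{\kappa N/2}$ the mean number, on $\mathcal A$, of critical points in one set $\mathcal B\cap\mathcal C$.

Let $J$ range over the index sets of size at most $C\sqrt\delta N$ that contain $\{i:|V'(\sigma_i)|>\delta^{-1/4}\}$. There are at most $e^{\kappa N/4}$ of them, and the convex sets
\[
\mathcal B_J=\{\tau\in\mathcal B:|\tau_i-\sigma_i|\le\sqrt\delta\text{ for }i\notin J\}
\]
cover $\mathcal B$. Fix $J$ and put $\eta=\delta^{1/8}$. Compress $\nabla^2H(\sigma)$ to $\{x\perp\sigma:x_J=0\}$. Let $S$ be the span of the eigenvectors with eigenvalues outside $[-\eta,\eta]$, and let $A$ be the compression to $S$. By \eqref{R2} and interlacing, $k=N-\dim S\le C\eta^{1/3}N$. By \ref{A3}, for $\tau\in\mathcal B_J$ the compressions to $S$ of both $\nabla^2H(\tau)$ and $M=\nabla^2(H+\eps X)(\tau)$ are within $C\eta^2$ of $A$.

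For $\tau\in\mathcal B_J\cap\mathcal C$, the matrix $M$ has nuclear norm at most $CN$, and $\|MP_S\|\le C\delta^{-1/4}$. The Schur complement of its $S$-block thus has nuclear norm at most $CN/\delta$. By the arithmetic-geometric mean inequality,
\begin{equation}\label{detb}
|\det M|\le e^{C\eta N}|\det A|\,\bigl(CN/(k\delta)\bigr)^k .
\end{equation}
Let $v=\eps^2p\nn\sigma^{2p-2}$. By \eqref{cov} and $\nn{\nabla H(\tau)}\le C\eps$, the density of $\eps\nabla X(\tau)$ at $-\nabla H(\tau)$ is at most
\[
e^{C\delta N}(2\pi v)^{-N/2}\exp\bigl(-\|P_S\nabla H(\tau)\|^2/2v\bigr).
\]
On each slice of $\mathcal B_J$ parallel to $S$, the map $\tau\mapsto P_S\nabla H(\tau)$ is injective with Jacobian at least $e^{-C\eta N}|\det A|$. The slices are indexed by a $k$-dimensional ball of volume at most $(CN/k)^{k/2}$. Hence the density integrates to at most $e^{C\eta N}|\det A|^{-1}(CN/(kv))^{k/2}$.

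By \eqref{detb} and the Kac--Rice formula \cite{AW,AAL}, the mean number of critical points in $\mathcal B_J\cap\mathcal C$ is at most $\exp(C\eta N+Ck\log(N/(k\eps)))$. For small $\delta$ this is below $e^{\kappa N/4}$. \qed

\section{From Approximate to Exact Critical Points}\label{s:lift}

\begin{proposition}\label{lift}
For all small $\delta$, depending on $I$ and $\kappa$, and all $s>\kappa$,
\[
\P(\Pack_N(\delta,\delta^b,I)\ge e^{sN})\le\P(\Pack_N(\delta/2,0,I^\kappa)\ge e^{(s-\kappa)N})+o(1).
\]
\end{proposition}

The proof rests on two lemmas. In both, $H$ is a fixed regular function, $S\subset\D$ is a fixed $\delta/2$-separated set, and $X$ is a copy of $X_N$ with coefficients $g$. The estimates are uniform in $H$ and $S$. Put
\[
M=C_1\delta^{-2p},\qquad t(\eta)^2=\eta^{1/3}N+\sqrt N,
\]
where $C_1$ is a large constant.

\begin{lemma}\label{step}
Let $\delta$ be small, $\eta\le\delta^{20p}$, $t=t(\eta)$, and $N$ large. Suppose that $|S|\ge e^{Mt^2}$ and $\|\nabla H\|\le M\eta^{10}t$ on $S$. With probability at least $1-4e^{-\sqrt N}$, at least $e^{-Mt^2}|S|$ points $\sigma\in S$ admit $a\in\R^N$ with
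\[
\|a\|_\infty\le3M\eta^7,\qquad\|\nabla(H+\eta^{10}X)(\sigma+a)\|\le(M-\tfrac18)\eta^{10}t .
\]
\end{lemma}

\begin{lemma}\label{last}
Let $\eps=\eta_*^{10}$. Suppose that $|S|\ge e^{\kappa N/2}$ and $\|\nabla H\|\le\eps^2$ on $S$. With probability $1-o(1)$, at least $e^{-\kappa N/2}|S|$ points of $S$ lie within Euclidean distance $\sqrt\eps$ of a critical point of $H+\eps X$.
\end{lemma}

\begin{proof}[\bf Proof of Proposition \ref{lift}]
Let $\eta_i=(1-\frac1{100M})^i\delta^{20p}$. From one index to the next, $\eta_i^{10}t(\eta_i)$ is multiplied by at least $1-\frac1{8M}$. Let $i_*=O(N^{0.45})$ be the first index with $M\eta_i^{10}t(\eta_i)\le\eta_*^{20}$. Define $a>0$ by $a^2+\sum_{i<i_*}\eta_i^{20}+\eta_*^{20}=1$. With independent copies $X^i$ of $X_N$, set
\[
H^0=aX_N-\sum_jV(\sigma_j),\qquad H^{i+1}=H^i+\eta_i^{10}X^i\quad(i<i_*).
\]
Then $H^{i_*}+\eta_*^{10}X^{i_*}$ has the law of $H_N$. By Lemma \ref{reg}, all the $H^i$ are regular with probability $1-o(1)$.

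Start from a set realizing $\Pack_N(\delta,\delta^b,I)\ge e^{sN}$. Since $\delta^b=\eta_0^{11}$ and $1-a\le CM\eta_0^{20}$, its points satisfy $\|\nabla H^0\|\le M\eta_0^{10}t(\eta_0)$. Apply Lemma \ref{step} successively for $i<i_*$.

Each surviving point moves by at most $CM^2\eta_0^7\le\delta/8$ in $\ell^\infty$. Hence the points stay $3\delta/4$-separated, their values of $E$ change by at most $C\delta\le\kappa/2$, and they stay in $\D$. The logarithm of their number drops by at most
\[
M\sum_{i<i_*}t(\eta_i)^2\le CM^2\delta^{20p/3}N+O(N^{0.95})\le\kappa N/2 .
\]
Lemma \ref{last} completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{step}}

For $\sigma\in S$, put
\[
A=\nabla^2H(\sigma),\quad r=\frac{\nabla H(\sigma)}{\eta^{10}t},\quad Y=\frac{\nabla X(\sigma)}t,\quad K=\Bigl\{\frac{Aa}{\eta^{10}t}:\|a\|_\infty\le\eta^7\Bigr\}.
\]
Let $\Pi_K$ be the nearest point projection onto the symmetric convex set $K$. Set $r'=r-\Pi_{2MK}r$ and $Y'=Y-\Pi_KY$, so that $\|r'\|\le M$. Let $w=r'/\|r'\|$, or any unit vector if $r'=0$. If $r'\ne0$, then
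\begin{equation}\label{supp}
2M\max_{y\in K}|\lan{w,y}|=\lan{w,\Pi_{2MK}r}\le\|r\|\le M .
\end{equation}

Call $\sigma$ \emph{good} if $\lan{w,Y}\le-1$ and $\|Y'\|^2\le M/2$. For a good point, \eqref{supp} gives
\[
\|r'+Y'\|^2\le\|r'\|^2-\|r'\|+M/2\le(M-\tfrac14)^2 .
\]
Moreover $\eta^{10}t(r'+Y')=\nabla(H+\eta^{10}X)(\sigma)+Aa$ for some $a$ with $\|a\|_\infty\le3M\eta^7$. If $\|X\|\le C_p$, then by \ref{A3} this differs from $\nabla(H+\eta^{10}X)(\sigma+a)$ by at most
\[
C\sqrt N(\|a\|_\infty^2+\eta^{10}\|a\|_\infty)\le C\eta^{12}\sqrt N\le\eta^{10}t/8 .
\]
It remains to count good points. Let $L=C_2\delta^{-2p}t^2$, with $C_2$ large and $C_1$ much larger.

\emph{The first condition.} Let $G_\sigma=\lan{w,\nabla X(\sigma)}$. Given $\sigma,\sigma'\in S$, let $\Pi$ project onto $\sigma'^\perp$. Replacing $g$ by $\Pi^{\otimes p}g$ annihilates $G_{\sigma'}$ and does not increase variances. By \eqref{cov},
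\[
\E(G_\sigma-G_{\sigma'})^2\ge\nn{\Pi\sigma}^{2p-2}\|\Pi w\|^2 .
\]
This is at least $c\delta^{2p}$ unless $\sigma'$ is within $\nn\cdot$-distance $\delta/8$ of one of the lines $\R\sigma$, $\R w$. At most $C/\delta$ points of $S$ are so placed.

Split $S$ into groups of $\lceil e^L\rceil$ points, discarding the remainder. Each group contains $c\delta e^L$ points whose variables are $c\delta^p$-separated in $L^2$. By Sudakov's inequality and Gaussian concentration, it contains a point with $G_\sigma\le-t$ with probability at least $1-e^{-t^2}$. By Markov's inequality, with probability at least $1-2e^{-t^2}$, at least $e^{-L}|S|/8$ points satisfy the first condition.

\emph{The second condition.} Let $P$ be the spectral projection of $A$ for $[-\eta,\eta]$. By \eqref{R2}, $\E\|PY\|^2\le C$. The coordinates of $\xi=A^{-1}(1-P)\nabla X(\sigma)$ are centered Gaussians of variance at most $C\eta^{-2}$. Clip them at $\pm\eta^{-3}$ to get $\bar\xi$. Then $A\bar\xi/t\in K$ and $\E(\xi_i-\bar\xi_i)^2\le\eta^6\E\xi_i^4\le C\eta^2$. Since $\|V''(\sigma)\|^2\le CN$, we get $\E\|A(\xi-\bar\xi)\|^2\le C\eta^2N\le Ct^2$. Thus $\E\|Y'\|\le C$.

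As $\|Y'\|$ is $C/t$-Lipschitz in $g$, we have $\P(\|Y'\|^2>M/2)\le e^{-3L}$. So with probability at least $1-e^{-L}$, at most $e^{-2L}|S|$ points violate the second condition. At least $e^{-2L}|S|\ge e^{-Mt^2}|S|$ good points remain. \qed

\subsection{Proof of Lemma \ref{last}}

Here constants may depend on $\delta$ and $\kappa$, and $\lesssim$ hides a fixed power of $N$.

\emph{Step 1: a spread subfamily.} Let $\Lambda=\kappa N/(4R^2)$. Among closed $\nn\cdot$-balls $B(m,r)$, choose one maximizing $\log|S\cap B(m,r)|-\Lambda r^2$, and let $S'=S\cap B(m,r)$. Then $\nn m\le R$ and $|S'|\ge e^{-\kappa N/4}|S|$.

For a unit vector $w$ and $x>0$, the points of $S'$ with $\lan{\sigma-m,w}\ge x\sqrt N$ lie in a ball of radius $\sqrt{r^2-x^2}$. By maximality, their proportion is at most $e^{-\Lambda x^2}$. Also, at most one point is closer than $\delta/4$ to $m$. Discarding less than half of $S'$, we obtain points $\sigma_1,\dots,\sigma_J\in\R^N$ such that the vectors $\tau_j=\sigma_j-m$ satisfy
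\[
\nn{\tau_j}\ge\delta/4,\qquad\lan{\tau_j,\sigma_j}\ge\delta^2N/32 .
\]

Let $A_j=\nabla^2H(\sigma_j)$, and let $P_j$ be its spectral projection for $[-\eta_*,\eta_*]$, with range $\mathcal V_j$. By \eqref{R3}, $\dim\mathcal V_j\le N^{0.3}$. Put
\[
F_j=\mathcal V_j+\mathrm{span}(\sigma_j,m),\qquad\rho_{jl}=\nn{P_{F_l}\tau_j}+\nn{P_{F_j}\tau_l}.
\]
Using a $1/2$-net of the unit sphere of $F_l$, we find
\begin{equation}\label{spread}
J^{-2}\#\{(j,l):\rho_{jl}\ge x\}\le e^{-cNx^2}\qquad\text{for }x\ge N^{-0.34}.
\end{equation}

\emph{Step 2: reduction to $\mathcal V_j$.} Let $\mathbb B=\{\|g\|\le N^p\}$. For $g\in\mathbb B$, the map
\[
a\mapsto a-A_j^{-1}(1-P_j)\nabla(H+\eps X)(\sigma_j+a)
\]
is a contraction of the ball of radius $\eps^{0.8}$ in $\mathcal V_j^\perp$. Its fixed point $a_j(g)$ is $C^1$. With $\tilde a_j(g)=-\eps A_j^{-1}(1-P_j)\nabla X(\sigma_j)$, it satisfies
\[
\|a_j\|+\|Da_j\|\lesssim\eps^{0.9},\qquad\|a_j-\tilde a_j\|\lesssim\eps^{1.7}.
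\]
Define $\Psi_j(g)=\eps^{-1}\nabla(H+\eps X)(\sigma_j+a_j)\in\mathcal V_j$, and the linear map $\mathsf L_jg=P_j\nabla X(\sigma_j)$. Since $P_jA_ja_j=0$, Taylor's formula gives
\begin{equation}\label{c1}
\|\Psi_j-\mathsf L_j\|_{C^1(\mathbb B)}\lesssim\eps^{0.8}.
\end{equation}

\emph{Step 3: a second moment.} Let $Q_j$ be the $p$-th tensor power of the projection onto $\tau_j^\perp$. Write $\mathsf L_j=\mathsf A_j+\mathsf B_j$ with $\mathsf A_j=\mathsf L_jQ_j$. The vectors $\mathsf A_jg$ and $\mathsf B_jg$ are independent.

The tensor $\mathsf L_j^\top w$ represents a multiple of the polynomial $\lan{\sigma_j,x}^{p-1}\lan{w,x}$. For $w\neq0$ this polynomial is not invariant under translation by $\tau_j$, so $\mathsf B_j^\top w\ne0$. The norm of $\mathsf B_j^\top w$ depends only on the Gram matrix of $\sigma_j/\sqrt N,\tau_j/\sqrt N,w$. By compactness, $c\le\mathsf B_j\mathsf B_j^\top\le C$. The ranges of $\mathsf A_l^\top$ and $\mathsf B_l^\top$ lie in $F_l^{\otimes p}$, on which $1-Q_j$ has norm at most $C\rho_{jl}$. Hence
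\begin{equation}\label{cross}
\|\mathsf A_l\mathsf B_j^\top\|+\|\mathsf B_l\mathsf B_j^\top\|\le C\rho_{jl}.
\end{equation}

Let $k=N^{0.31}$. Let $p_j$ be the density of $\mathsf B_jg$, and $v_j$ the volume of a ball of radius $\eps^3$ in $\mathcal V_j$; both equal $1$ if $\mathcal V_j=\{0\}$. Set
\[
W_j=\frac{\mathbf 1\{g\in\mathbb B,\ \|\Psi_j\|\le\eps^3,\ \|\mathsf B_jg\|^2\le k\}}{v_j\,p_j(\mathsf B_jg)}\le e^{CN^{0.75}} .
\]
Condition on the projection $g^\perp$ of $g$ onto $\ker\mathsf B_j$. By \eqref{c1}, the map $\mathsf B_jg\mapsto\Psi_j$ is the translation by $\mathsf A_jg^\perp$, up to a $C^1$ error $\lesssim\eps^{0.8}$. So $\E[W_j\mid g^\perp]\le1+o(1)$. It equals $1+o(1)$ when $\|\mathsf A_jg^\perp\|^2\le k/2$ and $\|g^\perp\|\le N^p/2$. Therefore $\E W_j=1+o(1)$.

Now suppose that $\rho_{jl}$ is below a small constant. By \eqref{cross}, the joint density of $(\mathsf B_jg,\mathsf B_lg)$ is at most $e^{Ck\rho_{jl}}p_jp_l$ where $W_jW_l>0$. Condition on the projection of $g$ onto $\ker\mathsf B_j\cap\ker\mathsf B_l$. The map $(\mathsf B_jg,\mathsf B_lg)\mapsto(\Psi_j,\Psi_l)$ is defined on a convex set, and its derivative is within $C\rho_{jl}+\sqrt\eps$ of the identity. A change of variables gives
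\[
\E W_jW_l\le(1+o(1))e^{Ck\rho_{jl}}.
\]
By \eqref{spread}, the average of $e^{Ck\rho_{jl}}$ tends to $1$, and the remaining pairs have proportion at most $e^{-cN}$. Thus $J^{-1}\sum_jW_j\to1$ in $L^2$.

\emph{Step 4: invertibility.} Let $\mathcal E_j$ be the event that $\nabla^2(H+\eps X)(\sigma_j+a_j)$ has an eigenvalue in $[-\eps^{1.5},\eps^{1.5}]$. Let $g'$ be the projection of $g$ onto $\ker\mathsf L_j$, and $X'$ the corresponding polynomial. If $W_j>0$, then $\|g-g'\|\lesssim\eps^{0.8}$. The Hessian is then within $\lesssim\eps^{1.7}$ of
\[
M_j=\nabla^2H(\sigma_j+\tilde a_j(g'))+\eps\nabla^2X'(\sigma_j).
\]
Given $\nabla X(\sigma_j)$, the row of $M_j$ in the direction $\sigma_j$ is deterministic. Its block on $\sigma_j^\perp$ is a deterministic matrix plus a GOE matrix with entry variance of order $\eps^2/N$. The diagonal entry in the direction $\sigma_j$ is at most $-c$, because for $\sigma\in S$, by \ref{A2},
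\[
\lan{\sigma,\nabla^2H(\sigma)\sigma}\le(p-1)\lan{\sigma,\nabla H(\sigma)}-(q-p)\lan{\sigma,V'(\sigma)}\le-cN .
\]
Apply Theorem \ref{tools}(ii) to the Schur complement of this entry. It gives
\[
\P(g'\in\mathbb B,\ \|M_j^{-1}\|\ge\eps^{-1.5}/2)\lesssim\eps^{0.5}.
\]
Given $g'$, the density of $\mathsf L_jg$ is at most $C^k$. So \eqref{c1} yields $\E[W_j\mid g']\le e^{Ck}$. Hence $\E W_j\mathbf 1_{\mathcal E_j}\le e^{Ck}\eps^{0.4}\to0$.

With probability $1-o(1)$, therefore, at least $\frac12Je^{-CN^{0.75}}$ indices have $W_j>0$ while $\mathcal E_j$ fails. For these, the gradient at $\sigma_j+a_j$ has norm at most $\eps^4$, and the inverse Hessian has norm at most $\eps^{-1.5}$. The Newton map with this fixed Hessian contracts the ball of radius $\eps^2$ around $\sigma_j+a_j$. Its fixed point is a critical point. \qed

\section{Establishing the Limit}\label{s:size}

\begin{proposition}\label{size}
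Let $s>\kappa$. If $\limsup_N\P(\Pack_N(\delta,0,I)\ge e^{sN})>0$ for some $\delta>0$, then $(I^\kappa,s-\kappa)$ is attainable.
\end{proposition}

We deduce this from the convergence of a free energy. Fix $K,\theta>0$ and $\zeta\in(0,1)$. A configuration is a pair $\omega=(\xi,v)\in[-K,K]^N\times[0,\theta]^N$, with spin $\sigma=\xi+v$. Integrals in $\xi$ and $v$ are against the uniform probability measures. Let $\psi(x,y)$, $\partial_y\psi$, $\partial_y^2\psi$ be bounded and Lipschitz on $[-K,K+\theta]\times\R$. Let $\phi:[-K,K+\theta]\to\R^2$ and $\chi:\R^2\to\R$ be Lipschitz. Define
\begin{equation}\label{U}
U_N(\omega)=\sum_i\psi(\sigma_i,\partial_iX_N(\sigma))+N\chi\Bigl(\frac1N\sum_i\phi(\sigma_i)\Bigr),\qquad
\mathcal G(U)=\frac1\zeta\log\int\Bigl(\int e^{U}dv\Bigr)^\zeta d\xi .
\end{equation}

\begin{theorem}\label{fe}
The sequence $F_N=N^{-1}\E\,\mathcal G(U_N)$ converges.
\end{theorem}

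\subsection{Penalties}

Let $N=kn$, and split the indices into blocks $B_1,\dots,B_k$ of size $n$. Let $X^{\rm sp}(\sigma)=\sum_jX_n^j(\sigma_{B_j})$, with independent copies $X^j_n$ of $X_n$. Fix an integer $T$ and put $\tau=T^{-1/2}$. In the proof of Theorem \ref{fe}, $C$ is independent of $n,k,T$, while $C_T$ may depend on $T$. The symbol $o(1)$ refers to $n\to\infty$, uniformly in $k$.

An \emph{environment} $\bY=(Y_1,\dots,Y_T)$ consists of continuous maps $Y_t:[-K,K+\theta]^N\to\R^N$, called slices. Define $U=U(\omega,\bY)$ by \eqref{U}, with $\nabla X_N$ replaced by $\tau\sum_tY_t$. Under $\E_t$ the slices are independent. The first $t$ are distributed as $\nabla X_N$, and the others as $\nabla X^{\rm sp}$.

Permutations act on slices by $(\pi Y)(\pi\sigma)=\pi(Y(\sigma))$. We say that $(\omega,\bY)$ and $(\omega',\bY')$ are \emph{$h$-close} if $\omega'=\pi\omega$ for some $\pi$ that moves at most $hN$ indices, and
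\[
\frac1N\sum_i|Y_t'(\pi\sigma)_i-Y_t(\sigma)_i|\wedge1\le h\qquad\text{for all }t\text{ and all }\sigma .
\]

\begin{definition}
A \emph{penalty} is a function $\lambda=\max_af_a(\omega,\bY)$, given for each $(n,k)$, with the following properties. The constant $L$ and the modulus of continuity $\varpi$ must be independent of $(n,k)$.
\begin{enumerate}[label=(\roman*)]
\item There are at most $e^{Lk}$ functions $f_a$, each bounded by $L$.
\item Each $f_a$ changes by at most $\varpi(h)$ between $h$-close arguments.
\item The $k$ cyclic shifts of the blocks permute the family $\{f_a\}$, and the average of each $f_a$ over these shifts is zero.
\end{enumerate}
\end{definition}

Penalties are nonnegative, and positive combinations of penalties are penalties. For $y\in\R^N$ with average $\bar y$ and block averages $\bar y_j$, put $\osc(y)=k^{-1}\sum_j|\bar y_j-\bar y|$. This is a maximum of $2^k$ linear forms. So $\osc(y(\omega,\bY))$ is a penalty if $y$ has bounded coordinates, commutes with the shifts, and is uniformly continuous in $N^{-1}\|\cdot\|_1$ in the sense of (ii).

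We will use the following observation twice. Consider a metric probability space on which $1$-Lipschitz functions are sub-Gaussian with variance $C/N$. Let $f_a$ be $e^{Lk}$ uniformly bounded functions on it, with a common modulus of continuity. Then
\begin{equation}\label{maxc}
\E\max_a|f_a-\E f_a|=o(1).
\end{equation}
Indeed, each $f_a$ is within $\eps$ of a $C(\eps)$-Lipschitz function, so the left side is at most $2\eps+C'(\eps)\sqrt{k/N}$.

\begin{proposition}\label{slice}
For each $1\le t\le T$ and each penalty $\lambda$, there is a penalty $\lambda'$ with
\[
N^{-1}\E_t\,\mathcal G(U-N\lambda')\le N^{-1}\E_{t-1}\,\mathcal G(U-N\lambda)+C\tau^3+o(1).
\]
The constant $C$ does not depend on $\lambda$.
\end{proposition}

\begin{proof}[\bf Proof of Theorem \ref{fe}]
Let $\lambda_0=C\,\osc(\phi_1(\sigma))+C\,\osc(\phi_2(\sigma))$. Under $\E_0$, the function $U-N\lambda_0$ is at most a sum of $k$ independent copies of $U_n$. Since $\mathcal G$ is monotone and additive over blocks, $T$ applications of Proposition \ref{slice} give a penalty $\lambda=\max_af_a$ with
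\[
N^{-1}\E_T\,\mathcal G(U-N\lambda)\le F_n+C\tau+o(1).
\]
By convexity of $\mathcal G$, the left side is at least $F_N-\E_T\lambda(\omega,\bY)$, where $\omega$ is drawn from the probability measure $D\mathcal G(U)$. The joint law of $(\omega,\bY)$ is invariant under all permutations.

For fixed $(\omega,\bY)$, the functions $\pi\mapsto f_a(\pi\omega,\pi\bY)$ have mean zero by (iii). By (ii), they have modulus $\varpi$ in the normalized Hamming distance. Theorem \ref{tools}(iii) and \eqref{maxc} give $\E_T\lambda=o(1)$. Hence $\sup_kF_{kn}\le F_n+C\tau+o(1)$.

Finally, the coupling $X_{N+1}(\sigma,0)=(\frac N{N+1})^{(p-1)/2}X_N(\sigma)$ gives $|U_{N+1}-U_N|\le C\sqrt N(1+\|X_{N+1}\|)$, so $F_{N+1}-F_N\to0$. Thus $\limsup F_N\le\liminf F_n+C\tau$, and we let $T\to\infty$.
\end{proof}

\subsection{Auxiliary Lemmas}

Fix $t$. Let $\bY^\circ$ be the environment without $Y_t$, and let $y^\circ=\tau\sum_{t'\ne t}Y_{t'}(\sigma)$. A penalty is \emph{reduced} if it depends only on $(\omega,\bY^\circ)$. Put
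\[
\rho_i=\tau\,\partial_y\psi(\sigma_i,y_i^\circ),\qquad x(\omega)=(x^1,x^2)=(\sigma,\rho)\in\R^{2N},\qquad\alpha=\tau^3 .
\]
Let $g$ collect the coefficients of independent copies of $X_N$ and $X^{\rm sp}$, used for slice $t$. For $r\in[0,1]$, the linearized interpolation is
\begin{align*}
\hat U_r={}&\sum_i\Bigl(\psi+\frac{p\tau^2}2\nn\sigma^{2p-2}\partial_y^2\psi\Bigr)(\sigma_i,y_i^\circ)+N\chi\Bigl(\frac1N\sum_i\phi(\sigma_i)\Bigr)\\
&+\lan{\rho,\sqrt r\,\nabla X_N(\sigma)+\sqrt{1-r}\,\nabla X^{\rm sp}(\sigma)} .
\end{align*}

We add a weak cascade of fields through the Parisi equation, as in \cite{AC,CHI}. Given a bounded function $A(\omega)$, solve
\[
\partial_s\Phi+\tfrac12(\Delta\Phi+s\|\nabla\Phi\|^2)=0,\qquad z\in\R^{2N},
\]
backward in $s$. On $[\zeta,1]$ we do this for each $\xi$, starting from $\log\int e^{A+\alpha\lan{z,x}}dv$. On $[0,\zeta)$ we start from $\zeta^{-1}\log\int e^{\zeta\Phi(\zeta,z)}d\xi$. Set $\mathcal F(A)=\Phi(0,0)$.

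Let $dZ_s=s\nabla\Phi(s,Z_s)ds+dB_s$, where $B$ is a Brownian motion and $Z_0=0$. At time $\zeta$, draw $\xi$ with density proportional to $e^{\zeta\Phi(\zeta,Z_\zeta)}$. At time $1$, draw $v$ with density proportional to $e^{A+\alpha\lan{Z_1,x}}$. We call the law of $(\omega,Z)$ the \emph{Gibbs law} of $A$, and denote its filtration by $\mathscr F_s$. By the formulas of Girsanov and It\^o, its density with respect to the uniform and Wiener measures is $\exp\int s\,d\Phi$, with the jumps at $\zeta$ and $1$ included. After integration by parts, this is
\begin{equation}\label{dens}
\exp\Bigl(A(\omega)+\alpha\lan{Z_1,x(\omega)}-\int_0^1\Phi(s,Z_s)ds\Bigr).
\end{equation}

Perturb the terminal exponent $A+\alpha\lan{z,x}$ in a direction $f(\omega,z)$ that is affine in $z$, and let $M_s=\E[f(\omega,Z_1)\mid\mathscr F_s]$. Differentiating the equation and its two terminal conditions, and applying It\^o's formula, gives
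\begin{equation}\label{der}
D\Phi[f](s,Z_s)=M_s,\qquad D^2\Phi[f,f](s,Z_s)=\E\Bigl[\int_{(s,1]}s'\,d[M]_{s'}\Bigm|\mathscr F_s\Bigr].
\end{equation}
So $\Phi$ is convex in the terminal exponent. The drift of $Z$ is at most $C\sqrt N$. Consequently, if two terminal exponents differ by at most $a+a'\|z\|$, then
\begin{equation}\label{comp}
|\Phi-\Phi'|(s,z)\le a+a'(\|z\|+C\sqrt N).
\end{equation}
In particular $|\mathcal F-\mathcal G|\le C\tau^3N$.

Let $m_s=\E[x\mid\mathscr F_s]$. The martingale $\nabla\Phi=\alpha m_s$ has diffusion coefficient $\nabla^2\Phi$. Together with \eqref{der}, this gives
\begin{equation}\label{hess}
\alpha^2s\,\mathrm{Cov}(x\mid\mathscr F_s)\le\nabla^2\Phi,\qquad\E\int_0^1\|\nabla^2\Phi\|_{\rm HS}^2\,ds\le CN .
\end{equation}

For a reduced penalty $\lambda$, set $\varphi(r,\lambda)=N^{-1}\E\,\mathcal F(\hat U_r-N\lambda)$. Let $\E_{r,\lambda}$ average over the disorder and the Gibbs law of $\hat U_r-N\lambda$. Let $\mu=\mu_{r,\lambda}$ be the conditional law of $(g,Z)$ given $(\omega,\bY^\circ)$. By \eqref{dens}, $\mu$ is defined for every $(\omega,\bY^\circ)$ and commutes with the block shifts. Its density with respect to the Gaussian measure is proportional to $e^{-W}$, where $W$ is \emph{convex} and $C\sqrt N$-Lipschitz. So Theorem \ref{tools}(iv) applies to it.

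\begin{lemma}[Stability]\label{stab}\
\begin{enumerate}[label=(\roman*)]
\item If $|r-r'|+\sup|\lambda-\lambda'|\le h\le1$, then $W_2(\mu_{r,\lambda},\mu_{r',\lambda'})\le Ch^{1/4}\sqrt N$.
\item If $\lambda$ has modulus $\varpi$, then the laws $\mu,\mu'$ at $h$-close arguments satisfy $W_2(\mu,\mu')^2\le C_T(\sqrt h+\varpi(h))N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Xi=1+\|X_N\|+(k^{-1}\sum_j\|X_n^j\|^2)^{1/2}$. By Cauchy--Schwarz, both fields $Y=\nabla X_N,\nabla X^{\rm sp}$ satisfy
\begin{equation}\label{Ylip}
\nn{Y(\sigma)}\le C\,\Xi,\qquad N^{-1}\|Y(\sigma)-Y(\sigma')\|_1\le C\,\Xi\,\nn{\sigma-\sigma'} .
\end{equation}
In case (ii), relabel the configurations of the second system by $\pi$. This preserves the integrals in $\xi$ and $v$. In both cases the terminal exponents then differ by at most $\beta(N\Xi+\sqrt N\|z\|)$, with $\beta=C\sqrt h$ in (i) and $\beta=C_T(\sqrt h+\varpi(h))$ in (ii). By \eqref{comp},
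\[
|W-W'|\le C\beta\bigl(N\Xi+\sqrt N\sup_s\|Z_s\|\bigr).
\]
The bracket is $C\sqrt N$-Lipschitz and has Gaussian mean at most $CN$. Both laws are within $C\sqrt N$ of the Gaussian measure in $W_2$, so its mean under each is at most $CN$. Hence
\[
\mathrm{KL}(\mu\|\mu')+\mathrm{KL}(\mu'\|\mu)=(\mu-\mu')(W'-W)\le C\beta N,
\]
and Theorem \ref{tools}(iv) concludes.
\end{proof}

\begin{lemma}[Linearization]\label{lin}
Let $\lambda$ be reduced. Let $r=0$ and $Y_t=\nabla X^{\rm sp}$, or $r=1$ and $Y_t=\nabla X_N$. Under the disorder and the Gibbs law of either $U-N\lambda$ or $\hat U_r-N\lambda$,
\[
N^{-1}|\E(U-\hat U_r)|\le C\tau^3+C(1-r)\,\E\,\osc(\sigma^2)+o(1).
\]
\end{lemma}

\begin{proof}
Both $U$ and $\hat U_r$ are $C\tau\sqrt N$-Lipschitz in $g$. By \eqref{dens} and \eqref{comp}, so is the log-density of $g$ given $(\omega,\bY^\circ)$ with respect to the Gaussian measure. This conditional law is therefore within $C\tau\sqrt N$ of the Gaussian measure in $W_2$. Let $y=Y_t(\sigma)$, a $C$-Lipschitz function of $g$, and
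\[
\mathcal R(y)=\sum_i\bigl[\psi(\sigma_i,y_i^\circ+\tau y_i)-\psi(\sigma_i,y_i^\circ)-\rho_iy_i\bigr].
\]
Since $\|\nabla\mathcal R(y)\|\le C\tau^2\|y\|$, the conditional mean of $\mathcal R$ is within $C\tau^3N$ of its Gaussian mean. The latter equals $\frac{\tau^2}2\sum_i\partial_y^2\psi(\sigma_i,y_i^\circ)\mathrm{Var}(y_i)+O(\tau^3N)$. By \eqref{cov}, $\mathrm{Var}(y_i)=pa^{p-1}+O(1/n)$. Here $a$ is the average of $\sigma^2$ over all indices if $r=1$, and over the block of $i$ if $r=0$.
\end{proof}

\begin{lemma}[Interpolation error]\label{err}
For each $r$ and each reduced penalty $\lambda$, there is a reduced penalty $\Gamma_{r,\lambda}\le C$ with
\[
\partial_r\varphi(r,\lambda)\le\E_{r,\lambda}\Gamma_{r,\lambda}+C\tau^3+C_Tn^{-1/4}.
\]
In the setting of Lemma \ref{stab}(i), $\sup|\Gamma_{r,\lambda}-\Gamma_{r',\lambda'}|\le C_Th^{1/4}$.
\end{lemma}

\begin{proof}
Consider two configurations with vector spins $x,\hat x$. By \eqref{cov}, the covariance of $\lan{\rho,\nabla X_N(\sigma)}$ between them is $N$ times a fixed polynomial in the averages of $x^a\hat x^{a'}$, $a,a'\in\{1,2\}$. For $X^{\rm sp}$, it is $n$ times the sum over blocks of the same polynomial in the block averages. Let $\hat x_s$ be a conditionally independent copy of $x$ given $\mathscr F_s$ and the disorder. Gaussian integration by parts and \eqref{der} give
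\begin{equation}\label{ibp}
\partial_r\varphi\le C\sum_{a,a'}\E\Bigl[\osc(x^ax^{a'})+\int_0^1\osc(x^a\hat x_s^{a'})ds\Bigr].
\end{equation}

Cut $[0,1]$ into $T^3$ equal intervals. Let $\gamma_l$ be a smooth probability density supported inside the $l$-th one, and set
\[
\tilde m_l=\int\gamma_l(s)m_s\,ds,\qquad\tilde Z_l=\int\gamma_l''(s)Z_s\,ds .
\]
For $s$ in the $l$-th interval, we replace $\hat x_s$ in \eqref{ibp} by $m_s$, then by $\tilde m_l$, then by $\mu(\tilde m_l)$.

Fix $a,a'$. Let $w_j\in\R^{2N}$ be the vector with $\lan{w_j,y}=\sum_{i\in B_j}x_i^ay_i^{a'}$. These vectors have disjoint supports and $\|w_j\|^2\le Cn$. By \eqref{hess},
\begin{equation}\label{n32}
\frac1k\sum_j\E\int_0^1\lan{w_j,\nabla^2\Phi\,w_j}ds\le\frac{Cn}{\sqrt k}\,\E\int_0^1\|\nabla^2\Phi\|_{\rm HS}\,ds\le Cn^{3/2}.
\end{equation}
By \eqref{hess} and \eqref{n32}, the first replacement costs at most $C\tau^3+C_Tn^{-1/4}$, where we use the trivial bound for $s\le\tau^3$. The increments of $m$ are orthogonal, so $\int\E\|m_s-\tilde m_l\|^2ds\le CN/T^3$. The second replacement thus costs at most $C\tau^3$.

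For the third, integrate by parts under $\mu$, once and twice, in the Cameron--Martin direction $s\mapsto\gamma_l(s)w$. The derivative of $W$ in this direction is $\alpha\lan{\tilde m_l,w}$. We obtain
\begin{equation}\label{mean}
\alpha\mu(\tilde m_l)=\mu(\tilde Z_l),\qquad
\mu\bigl(\lan{\alpha\tilde m_l-\tilde Z_l,w}^2\bigr)=\|w\|^2\!\int\gamma_l'^2+\int\gamma_l^2\,\mu\bigl(\lan{w,\nabla^2\Phi\,w}\bigr)ds .
\end{equation}
By log-concavity, $\mathrm{Var}_\mu\lan{\tilde Z_l,w}\le C_T\|w\|^2$. With \eqref{n32}, this gives $k^{-1}\sum_j\E\,\mathrm{Var}_\mu\lan{\tilde m_l,w_j}\le C_Tn^{3/2}$. So the third replacement costs at most $C_Tn^{-1/4}$, and we may take
\[
\Gamma_{r,\lambda}=C\sum_{a,a'}\Bigl[\osc(x^ax^{a'})+T^{-3}\sum_l\osc\bigl(x^a\mu(\tilde m_l^{a'})\bigr)\Bigr].
\]
By \eqref{mean}, the vector $\mu(\tilde m_l)$ changes by at most $C_TW_2(\mu,\mu')$ between two systems. Lemma \ref{stab} then shows that $\Gamma_{r,\lambda}$ is a penalty, and gives the last claim.
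\end{proof}

\subsection{Proof of Proposition \ref{slice}}

We may replace $\mathcal G$ by $\mathcal F$, at a cost of $C\tau^3$.

\emph{Step 1: reducing the penalty.} By convexity of $\mathcal F$ and Lemma \ref{lin}, every reduced penalty $\lambda'$ satisfies
\[
\varphi(0,\lambda')\le F+\E_{0,\lambda'}\bigl[\lambda+C\osc(\sigma^2)\bigr]+o(1),\qquad F:=N^{-1}\E_{t-1}\mathcal F(U-N\lambda)+C\tau^3 .
\]
Write $\lambda+C\osc(\sigma^2)=\max_af_a$. Define $\Lambda[\lambda']=\max_a\mu_{0,\lambda'}(f_a)$, where $Y_t=\nabla X^{\rm sp}$ is integrated out.

The map $g\mapsto\nabla X^{\rm sp}$ is $CN^{-1/2}$-Lipschitz for the distance $\sup_\sigma N^{-1}\|\cdot\|_1$. With \eqref{Ylip} and Lemma \ref{stab}(ii), this shows that $\Lambda[\lambda']$ is a reduced penalty. By log-concavity and \eqref{maxc},
\begin{equation}\label{red}
\varphi(0,\lambda')\le F+\E_{0,\lambda'}\Lambda[\lambda']+o(1),\qquad\text{uniformly in }\lambda'.
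\end{equation}

Set $\lambda^0=0$ and $\lambda^{i+1}=\lambda^i+h\Lambda[\lambda^i]$. By Lemma \ref{stab}(i), we can choose $h$, independent of $i,n,k$, so that $\sup|\Lambda[\lambda^{i+1}]-\Lambda[\lambda^i]|\le\tau^3$. Let $d_i=\varphi(0,\lambda^i)-F-2\tau^3$. For large $n$, convexity and \eqref{red} give
\[
d_i-d_{i+1}\ge h\,\E_{0,\lambda^{i+1}}\Lambda[\lambda^i]\ge h\,d_{i+1}.
\]
Since $d_0$ is bounded, $d_i\le\tau^3$ after a number of steps independent of $(n,k)$. This yields a reduced penalty $\lambda_0$ with $\varphi(0,\lambda_0)\le F+3\tau^3$.

\emph{Step 2: interpolation.} Take a partition $0=r_0<\dots<r_m=1$. On $[r_i,r_{i+1}]$, define
\[
\lambda_r=\lambda_{r_i}+(r-r_i)\Gamma_{r_i,\lambda_{r_i}}.
\]
If the mesh is small, depending only on $T$, Lemma \ref{err} gives
\[
\frac d{dr}\varphi(r,\lambda_r)\le\E_{r,\lambda_r}\bigl[\Gamma_{r,\lambda_r}-\Gamma_{r_i,\lambda_{r_i}}\bigr]+C\tau^3+o(1)\le C\tau^3+o(1).
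\]
So $\lambda'=\lambda_1$ is a reduced penalty with $\varphi(1,\lambda')\le F+C\tau^3+o(1)$.

\emph{Step 3: undoing the linearization.} Apply convexity at $U-N\lambda'$, and Lemma \ref{lin} with $r=1$. This gives $N^{-1}\E_t\mathcal F(U-N\lambda')\le\varphi(1,\lambda')+C\tau^3+o(1)$. \qed

\subsection{Proof of Proposition \ref{size}}

We may assume $\delta\le1$, and we work on $\{\|X_N\|\le C_p\}$. With $\ell_0(y)=y^2/(1+y^2)$, define the loss
\[
\ell(\sigma)=\frac1N\sum_i\ell_0(\partial_iH_N(\sigma))+\mathrm{dist}(E(\sigma),I)+(\nn{V'(\sigma)}^2-R^2)_+ .
\]
Fix a small $\eps>0$. Put $\theta=\delta/2$ and $\beta=\eps^{-1}\log(2K/\theta)$. The function $U_N=-\beta N\ell/\zeta$ is of the form \eqref{U}.

Suppose that $\D$ contains $e^{sN}$ critical points that are $\delta$-separated and have $E\in I$. Clip their coordinates at $\pm(K-1)$. As $2q_2-2>q_2$, each clipped point $\sigma^K$ satisfies $\nn{\sigma-\sigma^K}+\ell(\sigma^K)\le CK^{-c}$. For large $K$, the cubes $\sigma^K-[0,\theta]^N$ are disjoint. For $\xi$ in such a cube and $h\le\theta$, a proportion at least $(h/\theta)^N$ of the $v$ have $\|\xi+v-\sigma^K\|_\infty\le h$. Hence
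\[
\frac\zeta N\mathcal G(U_N)\ge s+\log\frac\theta{2K}-\beta(CK^{-c}+C_Kh)+\zeta\log\frac h\theta\ge s+\log\frac\theta{2K}-\frac\kappa4 ,
\]
if we take $K$ large, then $h$ small, then $\zeta$ small.

The variable $\mathcal G(U_N)/N$ is $O(N^{-1/2})$-Lipschitz in $g$, and its mean converges by Theorem \ref{fe}. So the same bound with $\kappa/3$ in place of $\kappa/4$ holds with probability tending to one, along all $N$. Let $\mathcal C=\{\ell\le\eps\}$. By the choice of $\beta$,
\[
e^{\zeta\mathcal G(U_N)}\le(2K)^{-N}\bigl(\mathrm{vol}(\mathcal C-[0,\theta]^N)+\theta^N\bigr).
\]
For every $a>0$, the $\delta'$-neighborhood of $[0,\theta]^N$ in $\nn\cdot$ has volume at most $e^{a\delta'^2N}(\theta+\sqrt{\pi/a})^N$. This is below $\theta^Ne^{\kappa N/3}$ for some $a$ and $\delta'$ that depend only on $\theta$ and $\kappa$. Thus $\mathcal C$ contains a $\delta'$-separated set of size at least $e^{(s-\kappa)N}$, and $\delta'$ does not depend on $\eps$.

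It remains to repair the points of $\mathcal C$. For $\sigma\in\mathcal C$, the set $J=\{i:|\partial_iH_N(\sigma)|>\eps^{1/4}\}$ has at most $2\sqrt\eps N$ elements. Let $\sigma'$ maximize $H_N$ over the coordinates in $J$, with the others fixed. Then $\partial_iH_N(\sigma')=0$ on $J$. Hence $\nn{V'(\sigma')}\le R+1+C\nn{\sigma'}^{p-1}$, which forces $\nn{V'(\sigma')}\le C$. H\"older's inequality on $J$ gives
\[
\nn{\sigma-\sigma'}+|E(\sigma)-E(\sigma')|\le C\eps^c,
\]
and therefore $\nn{\nabla H_N(\sigma')}\le C\eps^c$. For small $\eps$, we conclude that $\Pack_N(\delta'/2,C\eps^c,I^\kappa)\ge e^{(s-\kappa)N}$ with probability tending to one. \qed

\subsection{Proof of Theorem \ref{main}}

For the lower bound, let $u\in B^\circ$ be positive, and let $0<s<\Theta(u)$. Take a compact interval $I$ around $u$ and a small $\kappa$ with $I^\kappa\subset B$. The pair $(I,s)$ is attainable, and packing numbers increase as $\delta$ decreases. So Proposition \ref{lift} gives $\Crt_N(NB)\ge e^{(s-\kappa)N}$ with probability tending to one. The point $u=0$ is covered by Proposition \ref{low}.

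For the upper bound, let $s>\sup_{\overline B}\Theta$, and let $u\in\overline B$ be positive. There are a compact interval $I$ around $u$ and an arbitrarily small $\kappa$ such that $(I^{2\kappa},s)$ is not attainable. By Propositions \ref{cluster}, \ref{lift} and \ref{size},
\[
\P(\Crt_N(NI)\ge e^{(s+3\kappa)N})\to0 .
\]
A neighborhood of $u=0$ is handled by Proposition \ref{low} and Markov's inequality. When $\|X_N\|\le C_p$, all critical values lie in $[0,CN]$, so finitely many intervals suffice.

The last claim holds at every continuity point of the monotone function $u\mapsto\sup_{v\ge u}\Theta(v)$. \qed

\section{Analysis of the Quenched Complexity}\label{s:analysis}

We recall two results of \cite{CLS}. For $\sigma\ne0$, write $t=\nn\sigma$ and
\begin{gather*}
d=\frac{t^{2-p}V''(\sigma)}{\sqrt{p(p-1)}},\qquad a(\sigma)=\frac{\lan{\sigma,\sigma V''(\sigma)-(p-1)V'(\sigma)}}{N\sqrt{p(p-1)}},\\
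f(\sigma)=p\frac{\nn{V'(\sigma)}^2}{t^{2p-2}}-(p-1)\frac{\lan{\sigma,V'(\sigma)}^2}{N^2t^{2p}}.
\end{gather*}
By \cite[Proposition 3.1 and its proof]{CLS}, the nonzero critical points have intensity
\begin{equation}\label{KR}
\varrho_N(\sigma)=\frac1{\sqrt p}\Bigl(\frac{p-1}{2\pi}\Bigr)^{N/2}\frac{a(\sigma)}{t^{N+p}}e^{-Nf(\sigma)/(2p^2)}\,\E|\det(B(\sigma)+G)| .
\end{equation}
Here $G$ is a GOE matrix of size $N-1$ with off-diagonal variance $1/N$. The matrix $B(\sigma)$ is positive semidefinite with trace at most $\sum_id_i$; see the proof of \cite[Proposition 4.2]{CLS}.

Let $\nu_\sigma$ be the empirical measure of $d$, and let $\mu_{\rm sc}$ be the semicircle law on $[-2,2]$. By \cite[Propositions 4.1, 5.3 and 5.4]{CLS}, uniformly for $t$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{det}
\frac1N\log\E|\det(B(\sigma)+G)|=\int\log|\lambda|\,(\nu_\sigma\boxplus\mu_{\rm sc})(d\lambda)+o(1).
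\end{equation}

\subsection{Proof of Proposition \ref{low}}

\emph{First inequality.} If $E(\sigma)\le u$, then $t\le Cu^{1/q_1}$. Put $\gamma=t^{1-p}\nn{V'(\sigma)}$, so that $f\ge\gamma^2$. Separate the coordinates according to whether $|\sigma_i|\le Lt$, and use $V''(x)\le C|V'(x)/x|$ for the large ones. This gives $\mathrm{Tr}B/N\le C_Lt^{q_1-p}+C\gamma/L$.

For $\eta>0$, we have $|\det(B+G)|\le|\det(G+i\eta)|e^{\mathrm{Tr}B/\eta}$. Fix $\kappa>0$. By the semicircle law and \cite{GZ}, $\E|\det(G+i\eta)|\le e^{N(\kappa-1/2)}$ for small $\eta$ and large $N$. Taking $L$ large and then $u$ small, we get $\mathrm{Tr}B/(N\eta)-\gamma^2/(2p^2)\le\kappa$. Also $a(\sigma)\le CN^{q_2}t^{q_1}$. Integrating \eqref{KR} in polar coordinates bounds the mean number of nonzero critical points by $(p-1)^{N/2}e^{2\kappa N+o(N)}$.

\emph{Second inequality.} We may assume $p\ge3$. Fix a small $t$, and let $u=\E\,e(tZ)$ with $Z$ standard normal. Every small $u>0$ arises in this way. Fix an open interval $I\ni u$ and a small $\eps>0$.

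For $\nn\omega=1$, put $v(\omega)=t^{1-p}V'(t\omega)$. Let $A$ be the set of $\omega$ with $E(t\omega)\in I$ and $\nn{v(\omega)}\le\gamma:=Ct^{q_1-p}$. Its uniform measure tends to one. Let $w(\omega)$ be proportional to $\exp(-\|\nabla X_N(\omega)-v(\omega)\|^2/2\eps^2)$, normalized by $\E w(\omega)=1$. Add independent $N(0,\eps^2I_N)$ noises to the gradients at $\omega$ and $\omega'$. Then $\E w(\omega)w(\omega')$ is the ratio of their joint density at $(v(\omega),v(\omega'))$ to the product of their marginal densities.

Let $r=\lan{\omega,\omega'}/N$ and $r'=\lan{y,\omega'}/\sqrt N$, where $y\perp\omega$ is a unit vector with $v(\omega)\in\mathrm{span}(\omega,y)$. For $\omega,\omega'\in A$, we claim that
\[
\E w(\omega)w(\omega')\le C_\eps(1-r^{2p-2})^{-(N-4)/2}e^{C\gamma^2N(r^2+r'^2)} .
\]
By \eqref{cov}, the ratio factors over the plane of $\omega,\omega'$ and its complement. On the complement, the coordinates have a correlation $\rho$ with $|\rho|=p|r|^{p-1}/(p+\eps^2)$. Their factor is at most $(1-\rho^2)^{-(N-2)/2}e^{|\rho|\gamma^2N}$. On the plane, the factor is at most $C_\eps e^{C\gamma^2N}$, which suffices unless $r$ is small. For small $r$, expand the inverse covariance in the cross-covariance, which has norm $O(r)$. The first order term in the exponent is $O(|r|(|r|+|r'|)\gamma^2N)$, and the remainder is $O(r^2\gamma^2N)$. This proves the claim.

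For uniform $\omega'$, the density of $(r,r')$ is at most $N[(1-r^2)(1-r'^2)]^{(N-4)/2}$. Its product with the last bound is at most
\[
C_\eps N\Bigl(\frac{1-r'^2}{1+r^2+\dots+r^{2p-4}}\Bigr)^{(N-4)/2}e^{C\gamma^2N(r^2+r'^2)} .
\]
For small $t$ this is at most $C_\eps N$. Given $\kappa$, let $s=\frac12\log(p-1)-2\kappa$. If $t$ and $\delta$ are small, depending only on $\kappa$, the bound is at most $e^{-(s+\kappa)N}$ when $\nn{\omega-\omega'}\le2\delta$ and $N$ is large.

Let $A'=\{\omega\in A:\nn{\nabla X_N(\omega)-v(\omega)}\le2\eps\}$. Under the law tilted by $w(\omega)$, the vector $\nabla X_N-v$ is Gaussian with covariance at most $\eps^2$ and mean $O(\eps^2\sqrt N)$. So $\E\int_{A\setminus A'}w\le e^{-cN}$. By the Paley--Zygmund and Markov inequalities, with probability at least $c_\eps/N$,
\[
\int_{A'}w\ge\frac14,\qquad\iint_{A^2}w(\omega)w(\omega')\mathbf 1\{\nn{\omega-\omega'}\le2\delta\}\le\frac{e^{-sN}}{16}.
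\]
Apply Cauchy--Schwarz over the Voronoi cells of a maximal $\delta$-separated subset of $A'$. It shows that this subset has at least $e^{sN}$ points.

By Gaussian isoperimetry, $g$ is within distance $N^{1/4}$ of this event with probability tending to one. Such a change of $g$ moves the gradients on the sphere by $O(N^{1/4})$. Since $\nabla H_N(t\omega)=t^{p-1}(\nabla X_N(\omega)-v(\omega))$, we get $\P(\Pack_N(t\delta,3\eps,I)\ge e^{sN})\to1$. Hence $\Theta(u)\ge s$. \qed

\subsection{Proof of Theorem \ref{top}}

Note that $u_*>0$: on $\{\pm t\}^N$, Sudakov's inequality gives $u_N\ge ct^p-V(t)$ with probability tending to one. Define $\D$ with $u_0=u_*$. Let $\theta$ be small and $m=\lfloor\theta^2N\rfloor$. Constants do not depend on $\theta$.

\emph{Step 1: maxima have few small coordinates.} This is a form of the pseudogap argument from physics \cite{MW}. Fix $\sigma\in\D$ and an index set $J$ of size at least $C_1\theta^2N$. The compression of $\nabla^2X_N(\sigma)$ to $\R^J\cap\sigma^\perp$ is a GOE matrix. By \cite{GZ}, its top eigenvalue exceeds $c\sqrt{C_1}\,\theta$ outside an event of probability $e^{-c_\theta N^2}$. A net and a union bound extend this, with a smaller $c$, to all $\sigma\in\D$ and all $J$.

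On the other hand, $V''\le C\theta$ on $[-\theta,\theta]$ by \ref{A3}. So for large $C_1$, with probability tending to one, no local maximum in $\D$ has $C_1\theta^2N$ coordinates in $[-\theta,\theta]$. Let
\[
A=\bigl\{\sigma\in\D:E(\sigma)\ge u_*-\theta^2/2,\ \#\{i:|\sigma_i|\le\theta\}\le C_1\theta^2N\bigr\}.
\]
By the definition of $u_*$, the integral $\int_A\varrho_N$ is bounded away from zero along a subsequence.

\emph{Step 2: filling the gap.} For a constant $K$, each $\sigma\in\D$ has at least $N/2$ coordinates in $[-K,K]$. Choose disjoint sets $J_1,J_2$ of $m$ such indices. Define $\sigma'$ by moving the coordinates in $J_1$ anywhere in $[-\theta,\theta]$, and those in $J_2$ anywhere in $[K',K'+1]$. If the constant $K'$ is large, then $E(\sigma')\ge u_*+\theta^2$ for $\sigma\in A$. We claim that
\begin{equation}\label{surg}
\varrho_N(\sigma')\ge e^{-Cm-o(N)}\varrho_N(\sigma).
\end{equation}
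The quantities $t,a,f$ change by $O(m/N)$, so only \eqref{det} needs an argument.

For $\eta\in(0,1)$, let $\mathcal L(\nu)=\int\log|\lambda-i\eta|\,(\nu\boxplus\mu_{\rm sc})(d\lambda)$. Take $\mathsf m$ and $w$ from Theorem \ref{tools}(v) at $z=i\eta$. Then
\[
\mathcal L(\nu)=\int\log|x-w|\,\nu(dx)+\tfrac12\Re\,\mathsf m^2 .
\]
To see this, note that the right side is stationary in $\mathsf m$, differentiate both sides in $z$, and compare them at infinity. By stationarity, the derivative of $\mathcal L$ in $\nu$ is $\log|x-w|$. Its derivative under dilation is $1+\Re(w\mathsf m)$, which is bounded.

The measure $\nu_{\sigma'}$ arises from $\nu_\sigma$ by moving mass $2m/N$ and then dilating by $1+O(m/N)$. The mass leaves a bounded set. For large $K'$ it arrives in $[0,C\theta]\cup[3,\infty)$. Along the linear path between the two measures, $|w|\le2$. Taking real parts in the equation for $\mathsf m$,
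\[
\Re w\,\Bigl(1+\int\frac{\nu(dx)}{|x-w|^2}\Bigr)=\int\frac{x\,\nu(dx)}{|x-w|^2}\ge\int\frac{x\,\nu(dx)}{(x+2)^2}\ge c .
\]
The last bound holds because a fixed proportion of the coordinates of any $\sigma\in\D$ satisfy $c\le|\sigma_i|\le C$. Hence $\Re w\ge c/2$. So for small $\theta$, $\log|x-w|$ is bounded below where mass arrives and above where it leaves. Thus $\mathcal L$ drops by at most $Cm/N$, uniformly in $\eta$. Letting $\eta\downarrow0$ proves \eqref{surg}.

\emph{Step 3: counting.} Integrate \eqref{surg} over $\sigma\in A$ and the new coordinates, and sum over $J_1,J_2$. Given $\sigma'$, the set $J_1$ lies among at most $(C_1+2)m$ indices. There are at most $\binom Nm$ choices of $J_2$, and the erased coordinates lie in $[-K,K]^{2m}$. Therefore
\[
\binom{\lfloor N/4\rfloor}m^2(2\theta)^me^{-Cm-o(N)}\int_A\varrho_N\le2^{(C_1+2)m}\binom Nm(2K)^{2m}\,\E\,\Crt_N([N(u_*+\theta^2),\infty)).
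\]
Since $\binom{\lfloor N/4\rfloor}m^2/\binom Nm\ge(c/\theta^2)^m$, we obtain $\Sigma(u_*+\theta^2)\ge\theta^2(\log(1/\theta)-C)$. This is positive for small $\theta$. As $\Sigma$ is nonincreasing, $u_c\ge u_*+\theta^2$. \qed

\appendix
\section{Quoted Results}

\begin{theorem}\label{tools}\
\begin{enumerate}[label=(\roman*)]
\item (Restricted invertibility \cite{SS}.) If $P$ is an orthogonal projection of rank $k$ in $\R^N$, then $P_{JJ}\ge k/(4N)$ for some index set $J$ of size $\lfloor k/4\rfloor$.
\item (Wegner estimate \cite{APSSS}.) Let $G$ be an $N\times N$ GOE matrix with off-diagonal variance $1/N$, and let $A$ be deterministic and symmetric. Then $\E\,\mathsf n_\eta(A+G)\le CN\eta$, with $C$ universal.
\item (Maurey's inequality \cite{Led}.) On the symmetric group with the uniform measure and normalized Hamming distance, $1$-Lipschitz functions are sub-Gaussian with variance $C/N$.
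\item (\cite{Led,FU}.) Let $\gamma$ be the product of a standard Gaussian measure and a Wiener measure. Measure distances in the Cameron--Martin norm, and let $W_2$ be the quadratic Wasserstein distance. Let $\mu\propto e^{-W}\gamma$. If $W$ is $L$-Lipschitz, then $W_2(\mu,\gamma)\le L$. If $W$ is convex, then $W_2(\nu,\mu)^2\le2\,\mathrm{KL}(\nu\|\mu)$ for all $\nu$, and $1$-Lipschitz functions are sub-Gaussian with variance $1$ under $\mu$.
\item (Subordination \cite{Bia}.) Let $\mathsf m=\int(\lambda-z)^{-1}(\nu\boxplus\mu_{\rm sc})(d\lambda)$ with $\Im z>0$, and let $w=z+\mathsf m$. Then $\mathsf m=\int(x-w)^{-1}\nu(dx)$ and $|\mathsf m|^2\le\int|x-w|^{-2}\nu(dx)\le1$.
\end{enumerate}
\end{theorem}

\end{document}
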